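\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Leb{\mathrm{Leb}}
\DeclareMathOperator\Homeo{Homeo}
\DeclareMathOperator\Diff{Diff}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Fix{Fix}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Zero entropy and $C^1$ conjugacy on one-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an action of a countable group by homeomorphisms of the interval or the circle is topologically conjugate to $C^1$ actions with derivatives arbitrarily close to $\pm1$ if and only if it has zero entropy. In particular, every action of a group of subexponential growth is conjugate to a $C^1$ action, which answers a question of Kim, Matte Bon, de la Salle and Triestino. For actions without resilient pairs, zero entropy is also necessary for the existence of a single $C^1$ conjugate. We further show that an orientation-preserving $C^1$ action can be deformed by conjugacy to rotations exactly when it has no resilient pair, which answers a question of Navas. The proofs rest on a criterion for a measure class to contain a measure with continuous Radon--Nikodym derivatives.
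\end{abstract}

\maketitle

\section{Introduction}

Any action of a countable group by homeomorphisms of a compact one-manifold becomes bi-Lipschitz after a change of coordinates \cite{DKN}. It need not become $C^1$, and deciding when it does is a basic problem in one-dimensional dynamics; see \cite{Ghys,NavasBook} for background. Kim, Matte Bon, de la Salle and Triestino \cite{KMST} showed that an action whose orbits grow subexponentially can be made $C^1$ after blowing up a dense set of orbits. They asked whether, for groups of subexponential growth, a topological conjugacy is enough. In this paper we show that it is, and we replace the growth assumption by a condition which is both necessary and sufficient.

Throughout, $G$ is a countable group and $M$ is $[0,1]$ or $\mathbb{S}^1=\R/\Z$. Actions are by homeomorphisms, and may reverse the orientation. The letter $S$ always denotes a finite symmetric subset of $G$ containing the identity. An \emph{open interval} is an open subset of $M$ homeomorphic to $\R$. Given an action and an open interval $U$, let
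\[
P_S(U,n)=\text{maximal number of pairwise disjoint intervals among the } gU,\ g\in S^n.
\]
The action has \emph{zero entropy} if $P_S(U,n)^{1/n}\to1$ for all $S$ and $U$. This amounts to the vanishing, for every finitely generated subgroup, of the entropy of Ghys, Langevin and Walczak \cite{GLW}; see Remark \ref{r-entropy}. A \emph{resilient pair} is a pair $f,g\in G$ for which there is a non-degenerate compact interval $I\subset M$ such that $fI$ and $gI$ are disjoint subsets of $I$. A fixed point $p$ of a diffeomorphism $g$ is \emph{hyperbolic} if $|Dg(p)|\ne1$.

\begin{thm}\label{t-main}
For an action $\rho$ of a countable group $G$ on $M$, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item\label{i-ent} $\rho$ has zero entropy.
\item\label{i-C1} For all $S$ and $\varepsilon>0$, the action $\rho$ is topologically conjugate to an action $\rho'$ by $C^1$ diffeomorphisms such that $e^{-\varepsilon}\le|D\rho'(s)|\le e^{\varepsilon}$ for every $s\in S$.
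\item\label{i-Lip} For all $S$ and $\varepsilon>0$, the action $\rho$ is topologically conjugate to an action in which every $s\in S$ is $e^\varepsilon$-Lipschitz.
\item\label{i-res} $\rho$ has no resilient pair and is topologically conjugate to a $C^1$ action.
\end{enumerate}
When these conditions hold, the action in \ref{i-C1} can be chosen without hyperbolic fixed points.
\end{thm}

Since $P_S(U,n)\le|S^nx|$ for every $x\in U$, we obtain the answer to the question of \cite{KMST}.

\begin{cor}\label{c-growth}
If $G$ has no finitely generated subgroup of exponential growth, then every action of $G$ on $M$ is topologically conjugate to a $C^1$ action. The same holds for any action such that $|S^nx|^{1/n}\to1$ for all $S$ and all $x$ in a dense subset of $M$.
\end{cor}

Zero entropy is strictly weaker than this assumption: it can hold when all but three orbits grow exponentially (Example \ref{e-wreath}). If one asks for \emph{all} actions on the interval to be smoothable, however, then growth is the exact obstruction.

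\begin{cor}\label{c-groups}
All orientation-preserving actions of $G$ on $[0,1]$ are topologically conjugate to $C^1$ actions if and only if no left-orderable quotient of $G$ has a finitely generated subgroup of exponential growth.
\end{cor}

For an action $\rho\colon G\to\Diff^1_+(M)$ which is already $C^1$, the conjugates can be arranged along a path. By a \emph{deformation of $\rho$ to rotations} we mean a continuous path $(h_t)_{t\ge0}$ in $\Homeo_+(M)$, with $h_0=\mathrm{id}$, having the following property. For each $g\in G$, the maps $h_t\rho(g)h_t^{-1}$ form a continuous path in $\Diff^1_+(M)$, which converges in the $C^1$ topology to a rotation (to the identity if $M=[0,1]$) as $t\to\infty$.

\begin{thm}\label{t-path}
Let $\rho\colon G\to\Diff^1_+(M)$ be an action of a countable group.
\begin{enumerate}
\item There is a deformation of $\rho$ to rotations if and only if $\rho$ has no resilient pair. In that case the maps $h_t^{\pm1}$ can be chosen absolutely continuous.
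\item There is a deformation of $\rho$ to rotations in which all $h_t$ are $C^1$ diffeomorphisms if and only if no element of $\rho(G)$ has a hyperbolic fixed point.
\end{enumerate}
\end{thm}

A resilient pair generates a free semigroup, so we get the following consequence.

\begin{cor}\label{c-connected}
If $G$ contains no free semigroup on two generators, for instance if it is finitely generated of subexponential growth, then $\Hom(G,\Diff^1_+([0,1]))$ is path-connected.
\end{cor}

\subsection*{Context and previous work}
The closest result to Theorem \ref{t-main} is that of \cite{KMST} quoted above. It is stated there for actions on countable ordered sets, and we recover this form in Remark \ref{r-ordered}. Smoothing by a true conjugacy was obtained for finitely generated virtually nilpotent groups by Parkhe \cite{Parkhe}, even in class $C^{1+\alpha}$; see Escayola and Kleptsyn \cite{EK} for the critical regularity of nilpotent groups. No such gain is possible in Corollary \ref{c-growth}, because $\Diff_+^{1+\alpha}([0,1])$ has no subgroup of intermediate growth, by a theorem of Navas \cite{NavasGAFA}.

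In \cite{Navas2014}, Navas proved condition \ref{i-Lip} for finitely generated groups of subexponential growth. For $C^1$ actions of finitely generated nilpotent groups he proved condition \ref{i-C1}, the existence of a deformation to rotations, and Corollary \ref{c-connected}. He asked whether \ref{i-Lip} or \ref{i-C1} holds for every $C^1$ action without resilient pairs; the question is recalled in \cite[\S3]{KMST}. Theorems \ref{t-main} and \ref{t-path} answer both versions. The second part of Theorem \ref{t-path} is due to Farinelli \cite{Farinelli} for a single diffeomorphism of the interval. Whether every subgroup of $\Diff^1_+([0,1])$ without hyperbolic fixed points is close to the identity up to $C^1$ conjugacy was asked by Bonatti and Farinelli \cite{BF}.

The implication \ref{i-res}$\Rightarrow$\ref{i-ent} is not new. It was proved in class $C^2$ in \cite{GLW}, and in class $C^1$ by Hurder \cite{Hurder}; see also \cite{Walczak}. We do not use it, but reprove it through a stronger estimate (Proposition \ref{p-integral}). Non-smoothable actions without resilient pairs were found by Cantwell and Conlon \cite{CC}; see also \cite{GL}. Theorem \ref{t-main} says that positive entropy accounts for all such examples. It does not decide which actions \emph{with} resilient pairs are conjugate to $C^1$ actions, and we leave this problem aside.

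Our method differs from that of \cite{KMST}, where the derivatives are prescribed on wandering intervals. We look instead for a measure whose Radon--Nikodym derivatives are continuous. The main new point is Proposition \ref{p-measure}: such a measure exists in any measure class that contains almost invariant measures. It plays the part of the moderate $\ell^1$-functions of \cite{KMST}, and by itself it settles the case of groups of subexponential growth. In Section \ref{s-entropy} we construct a suitable measure class from zero entropy. In Section \ref{s-resilient} we show that, for a $C^1$ action without resilient pairs, the Lebesgue class is suitable.

\section{A measure-theoretic criterion for smoothability}\label{s-measure}

In this section $G$ acts by homeomorphisms on a compact metrisable space $X$. Measures are Borel, and finite unless otherwise stated. A measure is \emph{quasi-invariant} if its null sets are preserved by $G$. We write $|g|$ for the word length of $g\in\langle S\rangle$ with respect to $S$.

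\begin{defn}
A measure $\nu$ is \emph{$(S,\delta)$-invariant} if $\nu(sA)\le e^\delta\nu(A)$ for every $s\in S$ and every Borel set $A$. A measure $m$ is \emph{tame} if, for all $S$ and $\delta>0$, it is absolutely continuous with respect to some finite $(S,\delta)$-invariant measure.
\end{defn}

As $S$ is symmetric, an $(S,\delta)$-invariant measure also satisfies $\nu(sA)\ge e^{-\delta}\nu(A)$.

\begin{prop}\label{p-measure}
Let $m\neq0$ be a tame quasi-invariant measure on $X$, and fix $S$ and $\varepsilon>0$. There exist a probability measure $\mu$ equivalent to $m$, and continuous functions $c_g\colon X\to\R$, such that
\begin{equation}\label{e-conformal}
\mu(gA)=\int_Ae^{c_g}\,d\mu\qquad\text{for every $g\in G$ and every Borel set $A$.}
\end{equation}
Moreover $|c_s|\le\varepsilon$ for $s\in S$, and $c_g(x)=0$ whenever $gx=x$.
\end{prop}

Suppose that $X=M$, and that $\mu$ is a non-atomic probability measure of full support satisfying \eqref{e-conformal} with continuous $c_g$. Then $h(x)=\mu([0,x])$ defines a homeomorphism of $M$ sending $\mu$ to Lebesgue measure. The image of an interval $I$ by $hgh^{-1}$ has length $\int_I\exp(c_g\circ h^{-1})$. Hence $hgh^{-1}$ is a $C^1$ diffeomorphism, and
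\begin{equation}\label{e-derivative}
|D(hgh^{-1})|=\exp(c_g\circ h^{-1}).
\end{equation}
Proposition \ref{p-measure} therefore gives the following.

\begin{cor}\label{c-criterion}
If an action on $M$ admits a tame, quasi-invariant, non-atomic measure of full support, then it satisfies condition \ref{i-C1} of Theorem \ref{t-main}, with conjugates that have no hyperbolic fixed point.
\end{cor}

\begin{exmp}
If all finitely generated subgroups of $G$ grow subexponentially, then every measure $m$ is tame. Indeed, $\sum_{g\in\langle S\rangle}e^{-\delta|g|}g_*m$ is finite and $(S,\delta)$-invariant. (This average is the one used in \cite[Th\'eor\`eme A]{Navas2014}, where it is attributed to Deroin.) Taking $m=\sum_j2^{-j}(g_j)_*\Leb$ for an enumeration $(g_j)$ of $G$, we already get the first statement of Corollary \ref{c-growth}.
\end{exmp}

The proof of Proposition \ref{p-measure} uses two lemmas.

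\begin{lem}\label{l-tame}
Translates of tame measures are tame, and so are countable sums of tame measures with finite total mass. If $m$ is tame and quasi-invariant, then for all $S$ and $\delta>0$ there is an $(S,\delta)$-invariant measure equivalent to $m$.
\end{lem}

\begin{proof}
If $\nu$ is $(g^{-1}Sg,\delta)$-invariant, then $g_*\nu$ is $(S,\delta)$-invariant. A sum of positive multiples of $(S,\delta)$-invariant measures is $(S,\delta)$-invariant, and the coefficients can be chosen so that it is finite. This proves the first sentence. For the second, let $\nu\gg m$ be $(S,\delta)$-invariant, and put $Y=\{dm/d\nu>0\}$. The invariant set $\bigcap_{g\in G}gY$ has full $m$-measure. The restriction of $\nu$ to this set is as required.
\end{proof}

The next lemma combines approximation by continuous functions with the classical formula of McShane for extending Lipschitz functions.

\begin{lem}\label{l-approx}
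Let $\nu$ be a quasi-invariant measure and let $a>0$. Let $u\colon X\to\R$ be a Borel function such that $e^u\in L^1(\nu)$ and $|u\circ s-u|\le a$ almost everywhere for each $s\in S$. Then for every $\eta>0$ there is a continuous function $v$ such that $|v\circ s-v|\le a$ everywhere for each $s\in S$, and
\[
\int|e^v-e^u|\,d\nu<\eta,\qquad \nu\{|v-u|>\eta\}<\eta.
\]
\end{lem}

\begin{proof}
The truncations $u_R=\max(-R,\min(u,R))$ satisfy the same assumptions as $u$. They converge to $u$ pointwise, and $e^{u_R}\to e^u$ in $L^1(\nu)$. So we may assume that $|u|\le R$. Choose continuous functions $w_j$ with $|w_j|\le R$ and $w_j\to u$ almost everywhere, and set
\[
v_j(x)=\sup_{g\in\langle S\rangle}\bigl(w_j(gx)-a|g|\bigr).
\]
Only the finitely many $g$ with $a|g|\le2R$ matter, so $v_j$ is continuous. Clearly $|v_j|\le R$, and $|v_j\circ s-v_j|\le a$ for $s\in S$. By quasi-invariance, almost every $x$ satisfies $w_j(gx)\to u(gx)$ and $u(gx)\le u(x)+a|g|$ for all $g\in\langle S\rangle$. For such $x$ we have $v_j(x)\to u(x)$. By bounded convergence, $v=v_j$ works for large $j$.
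\end{proof}

\begin{proof}[Proof of Proposition \ref{p-measure}]
Choose finite symmetric sets $S=S_1\subset S_2\subset\cdots$ with union $G$, and put $\delta_k=2^{-k-1}\varepsilon$. By Lemma \ref{l-tame}, there are $(S_k,\delta_k)$-invariant measures $\nu_k$ equivalent to $m$. For $g\in S_k$ we can write
\[
\nu_k(gA)=\int_Ae^{b_{k,g}}\,d\nu_k,\qquad\text{with }|b_{k,g}|\le\delta_k.
\]
Define $u_k$ by $\nu_k=e^{u_k}\nu_{k+1}$. For $g\in S_k$ we have $u_k\circ g-u_k=b_{k,g}-b_{k+1,g}$ almost everywhere, and this is at most $2\delta_k$ in absolute value.

We define continuous functions $\varphi_k$ inductively, by $\varphi_1=0$ and $\varphi_{k+1}=\varphi_k+v_k$. Here $v_k$ is a continuous function, given by Lemma \ref{l-approx} applied to $\nu_{k+1}$ and $u_k$, such that
\begin{gather}
|v_k\circ g-v_k|\le2\delta_k\quad\text{everywhere, for all }g\in S_k,\label{e-v1}\\
\int e^{\varphi_k}|e^{v_k}-e^{u_k}|\,d\nu_{k+1}\le2^{-k},\qquad m\{|v_k-u_k|>2^{-k}\}\le2^{-k}.\label{e-v2}
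\end{gather}
We can achieve \eqref{e-v2} because $\varphi_k$ is bounded and $m\ll\nu_{k+1}$.

Set $\mu_k=e^{\varphi_k}\nu_k$, so that $\mu_{k+1}=e^{v_k-u_k}\mu_k$. By the first inequality in \eqref{e-v2}, the measures $\mu_k$ converge in total variation to a measure $\mu\ll m$. By the second inequality and the Borel--Cantelli lemma, the series $\sum_k(v_k-u_k)$ converges almost everywhere. Its exponential is $d\mu/d\mu_1$, so $\mu$ is equivalent to $m$.

Fix $g\in G$. By \eqref{e-v1}, the functions $\varphi_k\circ g-\varphi_k$ converge uniformly to a continuous function $c_g$. This function vanishes at the fixed points of $g$, and $|c_g|\le\sum_k2\delta_k=\varepsilon$ if $g\in S$. For large $k$ we have
\[
\mu_k(gA)=\int_A\exp\bigl(\varphi_k\circ g-\varphi_k+b_{k,g}\bigr)\,d\mu_k,
\]
and letting $k\to\infty$ gives \eqref{e-conformal}. It remains to normalise $\mu$.
\end{proof}

\section{$C^1$ realisation of actions of zero entropy}\label{s-entropy}

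We return to actions on $M$, and begin with two comments on the definition of zero entropy. First, it excludes resilient pairs. Indeed, if $f,g\in S$ and $fI$, $gI$ are disjoint subsets of $I$, then the positive words of length $n$ in $f,g$ give $2^n$ disjoint translates of the interior of $I$. Second, it agrees with the usual notion.

\begin{rem}\label{r-entropy}
Two points $x,y$ are $(n,\varepsilon)$-separated if $d(gx,gy)\ge\varepsilon$ for some $g\in S^n$. Let $N_S(n,\varepsilon)$ be the maximal size of a set of pairwise $(n,\varepsilon)$-separated points. The entropy of \cite{GLW} is $\lim_{\varepsilon\to0}\limsup_n\frac1n\log N_S(n,\varepsilon)$. If $x\in U$ and the intervals $g_iU$, with $g_i\in S^n$, are disjoint, then the points $g_ix$ are $(n,\varepsilon)$-separated for $\varepsilon=d(x,M\setminus U)$. Thus $P_S(U,n)\le N_S(n,\varepsilon)$. Conversely, let $\mathcal U$ be a finite family of open intervals such that every interval of length at least $\varepsilon$ contains one of them. Between two consecutive points of a separated set there is an interval $gU$ with $g\in S^n$ and $U\in\mathcal U$. Thus $N_S(n,\varepsilon)\le1+\sum_{U\in\mathcal U}P_S(U,n)$.
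\end{rem}

The goal of this section is the following.

\begin{prop}\label{p-existence}
An action of zero entropy on $M$ admits a tame, quasi-invariant, non-atomic measure of full support.
\end{prop}

A \emph{block} is a non-empty connected open subset $J$ of the interior of $M$ such that, for every $g\in G$, either $gJ=J$ or $gJ\cap J=\varnothing$. It is an open interval or the whole circle. The components of any invariant open subset of the interior of $M$ are blocks. We denote by $G_J$ the stabiliser of $J$. A block $J$ is \emph{flat} if $G_J$ preserves a non-atomic Radon measure of full support on $J$, possibly of infinite mass.

The first lemma is a local version of familiar facts on actions without resilient pairs; compare \cite[Chapter 2]{NavasBook} and \cite{BF}. We use H\"older's theorem in this form: a group of orientation-preserving homeomorphisms of the line or the circle, acting freely and minimally, is topologically conjugate to a group of translations or rotations (see \cite{Ghys} or \cite[\S2.2]{NavasBook}).

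\begin{lem}\label{l-dichotomy}
Suppose that the action has no resilient pair. Then every open interval $U$ contains a block or meets a flat block.
\end{lem}

\begin{proof}
Assume that $U$ contains no block. If $F\subset M$ is closed and invariant, then $F\cap U$ is connected or empty, since otherwise a component of $M\setminus F$ would lie in $U$. In particular, a nowhere dense closed invariant set meets $U$ in at most one point. Applying this to the union of two such sets, we see that at most one point of $U$ belongs to any such set. Let $U'\subset U$ be an open interval avoiding this point.

The boundary of a closed invariant set is closed, invariant and nowhere dense. Hence every closed invariant set either contains $U'$ or is disjoint from it. It follows that every orbit in the open set $O=\bigcup_ggU'$ is dense in $O$. The component $J$ of $O$ containing $U'$ is a block, on which $G_J$ acts minimally. We claim that $J$ is flat.

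Let $H\le G_J$ be the subgroup of elements preserving the orientation. It also acts minimally on $J$. To see this, suppose that $\gamma\in G_J\setminus H$, and let $F\ne\varnothing$ be $H$-invariant and closed in $J$. Then $F\cup\gamma F$ is $G_J$-invariant, so it equals $J$. By connectedness the $G_J$-invariant set $F\cap\gamma F$ is non-empty, so it equals $J$ too.

Suppose that some $f\in H$ has a fixed point in $J$ and is not the identity on $J$. Let $K$ be a component of $J\setminus\Fix(f)$, and $p\in J$ an endpoint of $K$, say the left one. Inverting $f$ if needed, we assume that it moves the points of $K$ to the left. By minimality there is $g\in H$ with $gp\in K$. Choose $z\in K$ so close to $p$ that $I=[p,z]$ satisfies $gI\subset K$. For large $j$ we have $f^jgI\subset(p,z]$. For large $j'$, the interval $f^{j'}I\subset I$ is then disjoint from $f^jgI$. This is a resilient pair, a contradiction.

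So the image of $H$ in $\Homeo_+(J)$ acts freely. By H\"older's theorem it preserves a non-atomic Radon measure $\lambda$ of full support. If $\gamma\in G_J\setminus H$, then $\lambda+\gamma_*\lambda$ is preserved by $G_J$.
\end{proof}

\begin{lem}\label{l-flat}
Suppose that the action has zero entropy, and that the open interval $U$ meets a flat block $J$. Then there is a non-atomic tame measure $m$ with $m(U)>0$.
\end{lem}

\begin{proof}
The $G_J$-invariant measure on $J$ extends to a $G$-invariant, $\sigma$-finite measure $\lambda$ on $\bigcup_ggJ$. Let $V\subset U\cap J$ be an open interval whose closure is a compact interval in $J$, so that $0<\lambda(V)<\infty$. We show that $m=\lambda|_V$ is tame.

Fix $S$ and $n$, and put $V_n=\bigcup_{g\in S^n}gV$. Choose a maximal disjoint family among the intervals $gV$, $g\in S^n$. Every such interval meets some member $W$ of the family, so it is contained in $W$ or contains an endpoint of $W$. Finitely many intervals through a common point are covered by two of them. Therefore
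\[
\lambda(V_n)\le5\,P_S(V,n)\,\lambda(V).
\]
For every $\delta>0$, the measure $\nu=\sum_{n\ge0}e^{-\delta n}\lambda|_{V_n}$ is thus finite, and $\nu\ge m$. It is $(S,\delta)$-invariant, because $\lambda(sA\cap V_n)\le\lambda(A\cap V_{n+1})$ for $s\in S$.
\end{proof}

In the remaining case there are blocks at all scales, and the measure is built on a tree of blocks.

\begin{lem}\label{l-tree}
Suppose that the action has zero entropy, and that the open interval $U$ meets no flat block. Then there is a non-atomic tame measure $m$ with $m(U)>0$.
\end{lem}

\begin{proof}
By Lemma \ref{l-dichotomy}, every open subinterval of $U$ contains a block. Start with a block $J_0\subset U$, and suppose that the block $J_k\subset U$ has been chosen. As it is not flat, some $\gamma\in G_{J_k}$ acts non-trivially on it. Choose an open interval $V$ with $\overline V\subset J_k$ and $\gamma V\cap V=\varnothing$, and let $J_{k+1}$ be a block in $V$.

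Let $X_k=\{gJ_k:g\in G\}$, a countable family of disjoint intervals. For $k\ge1$, the closure of each $K\in X_k$ lies in a unique element of $X_{k-1}$, its \emph{parent}. We denote by $[K]$ the set of elements of $X_k$ with the same parent as $K$. We have $[gK]=g[K]$, and each $[K]$ has at least two elements by the choice of $J_k$.

Choose finite symmetric sets $1\in S_1\subset S_2\subset\cdots$ with union $G$, and put $\delta_k=2^{-k}$. We claim that for each $k\ge1$ there is a summable function $w_k\colon X_k\to(0,\infty)$ such that
\begin{equation}\label{e-weights}
w_k(sK)\le e^{\delta_k}w_k(K),\qquad w_k(K)\le\frac12\sum_{K'\in[K]}w_k(K')
\end{equation}
for all $K\in X_k$ and $s\in S_k$. Consider a pair $A=\{A_1,A_2\}$ of distinct elements of $X_k$ with the same parent. Put $w_A(K)=e^{-\delta_kn}$, where $n$ is the least integer with $K\in S_k^nA$, and put $w_A(K)=0$ if there is no such integer. The function $w_A$ is summable, since the set $S_k^nA_i\subset X_k$ has $P_{S_k}(A_i,n)$ elements. It clearly satisfies the first inequality in \eqref{e-weights}. It also satisfies the second: if $K=gA_1$, say, with $g\in S_k^n$ and $n$ minimal, then $gA_2$ is another element of $[K]$, and $w_A(gA_2)\ge w_A(K)$. Both inequalities are preserved by positive linear combinations, and every $K$ belongs to some pair $A$. So a sum of all the $w_A$, with small enough positive coefficients, proves the claim.

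Now set $p_k(K)=w_k(K)/\sum_{K'\in[K]}w_k(K')$. By \eqref{e-weights},
\[
p_k(K)\le\tfrac12,\qquad p_k(sK)\le e^{2\delta_k}p_k(K)\quad\text{for }s\in S_k.
\]
Let $\Omega\subset\prod_{k\ge1}X_k$ be the space of nested sequences $K_1\supset K_2\supset\cdots$, with the product topology and the diagonal action of $G$. For each $k\ge1$, let $\nu_k$ be the finite measure on $\Omega$ that gives to the cylinder determined by $K_1\supset\dots\supset K_l$, for $l\ge k$, the mass
\[
w_k(K_k)\,p_{k+1}(K_{k+1})\cdots p_l(K_l).
\]
These measures have no atoms, as $p_i\le1/2$. They are all equivalent, because on each cylinder of length $k$ the measure $\nu_k$ is a positive multiple of $\nu_1$. An element of $S_k$ multiplies the above mass by at most $\exp(\delta_k+2\sum_{i>k}\delta_i)=e^{3\delta_k}$. Every open set is a disjoint union of such cylinders, so by outer regularity $\nu_k$ is $(S_k,3\delta_k)$-invariant.

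For each point of $\Omega$, the set $\bigcap_kK_k=\bigcap_k\overline{K_k}$ is a point or a compact interval. Distinct points of $\Omega$ give disjoint sets. Hence, outside a countable invariant subset of $\Omega$, this set is a single point, and we obtain a continuous, injective, equivariant map $\pi$ to $M$. The measure $m=\pi_*\nu_1$ is non-atomic, and $m(U)\ge w_1(J_1)>0$. It is tame, being equivalent to the $(S_k,3\delta_k)$-invariant measure $\pi_*\nu_k$ for every $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-existence}]
Enumerate the open intervals $U_i$ with rational endpoints, and the elements $g_j$ of $G$. Lemmas \ref{l-flat} and \ref{l-tree} give non-atomic tame probability measures $m_i$ with $m_i(U_i)>0$. By Lemma \ref{l-tame}, the measure $\sum_{i,j}2^{-i-j}(g_j)_*m_i$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}, first part]
Proposition \ref{p-existence} and Corollary \ref{c-criterion} give the implication \ref{i-ent}$\Rightarrow$\ref{i-C1}, as well as the last sentence of the theorem. The implication \ref{i-C1}$\Rightarrow$\ref{i-Lip} is obvious.

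Assume \ref{i-Lip}, and fix $S$, $U$ and $\varepsilon>0$. Let $h$ be a conjugacy that makes the elements of $S$ be $e^\varepsilon$-Lipschitz. For $g\in S^n$, the interval $h(gU)$ has length at least $e^{-\varepsilon n}|h(U)|$. So $P_S(U,n)\le e^{\varepsilon n}/|h(U)|$, and \ref{i-ent} follows.

Thus the first three conditions are equivalent. They imply \ref{i-res}, since zero entropy excludes resilient pairs. The implication \ref{i-res}$\Rightarrow$\ref{i-C1} is proved in Section \ref{s-resilient}.
\end{proof}

\begin{rem}\label{r-ordered}
Let $X$ be a countable set with a linear or circular order preserved by $G$, and suppose that $|S^nx|^{1/n}\to1$ for all $S$ and $x\in X$. Place disjoint open intervals $(J_x)_{x\in X}$ of total length $1$ in $M$, following the order of $X$, and let $g$ map $J_x$ affinely onto $J_{gx}$. This extends to an action on $M$. The orbit of a point of $J_x$ grows like that of $x$, so the action is conjugate to a $C^1$ action by Corollary \ref{c-growth}. This is the realisation theorem of \cite{KMST}.
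\end{rem}

\begin{proof}[Proof of Corollary \ref{c-groups}]
A countable subgroup of $\Homeo_+([0,1])$ is left-orderable \cite[Theorem 6.8]{Ghys}. So the condition is sufficient, by Corollary \ref{c-growth} applied to the image of $G$.

Conversely, let $Q$ be a left-orderable quotient of $G$. The affine construction of Remark \ref{r-ordered}, with $X=Q$, gives an action on $[0,1]$ and an open interval whose translates by distinct elements of $Q$ are disjoint. Put a rescaled copy of this action on each interval $[2^{-j-1},2^{-j}]$, $j\ge0$, and suppose that the resulting action of $G$ is conjugate to a $C^1$ action.

In the new coordinates, the copies live on invariant intervals $I_j$ with $|I_j|\to0$. By the mean value theorem, every element has derivative $1$ somewhere in $I_j$. Given $S$ and $\delta>0$, uniform continuity then gives $j$ such that $Ds\ge e^{-\delta}$ on $I_j$ for all $s\in S$. Let $W\subset I_j$ be an open interval with disjoint $Q$-translates. Its translates by $S^n$ have length at least $e^{-\delta n}|W|$, so the image of $S^n$ in $Q$ has at most $e^{\delta n}/|W|$ elements. As $S$ and $\delta$ are arbitrary, no finitely generated subgroup of $Q$ has exponential growth.
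\end{proof}

\section{On $C^1$ actions without resilient pairs}\label{s-resilient}

In this section $G$ acts on $M$ by $C^1$ diffeomorphisms. Given $S$, we write
\[
\Delta_n(x)=\max_{g\in S^n}|Dg(x)|.
\]
The functions $\Delta_n\ge1$ may grow exponentially at some points even when there is no resilient pair, because of hyperbolic fixed points. We show that they cannot do so on average.

\begin{prop}\label{p-integral}
Fix $S$.
\begin{enumerate}
\item If the action has no resilient pair, then $\bigl(\int_M\Delta_n(x)\,dx\bigr)^{1/n}\to1$.
\item If no element has a hyperbolic fixed point, then $(\max_M\Delta_n)^{1/n}\to1$.
\end{enumerate}
\end{prop}

The first two steps of the proof are a standard way of producing hyperbolic fixed points, by a selection of times in the manner of Pliss; compare \cite{DKN,Hurder,HL}. The remaining steps count these points. We write $B(x,\theta)$ for the open ball in $M$. For $0<\theta<1/4$, a point $q$ is a \emph{sink of radius $\theta$} if some $f\in G$ fixes $q$ and $f^j\to q$ uniformly on $B(q,\theta)$.

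\begin{lem}\label{l-sinks}
If there is no resilient pair, then distinct sinks of radius $\theta$ are at distance at least $\theta$.
\end{lem}

\begin{proof}
Let $q,q'$ be distinct sinks at distance less than $\theta$, and let $I$ be the shortest interval joining them. Let $f,f'$ be the corresponding elements. After squaring, they preserve the orientation. For large $j$, the intervals $f^jI$ and $f'^jI$ are short subintervals of $I$ containing $q$ and $q'$ respectively, so they are disjoint.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-integral}]
Fix $\kappa>0$. It suffices to bound the relevant quantity by $e^{\kappa n+o(n)}$. Let $L$ be an upper bound for the absolute values of the functions $\log|Ds|$, $s\in S$, and let $\omega$ be a common non-decreasing modulus of continuity for them. Choose $0<r<1/4$ with $\omega(r)\le\kappa/2$, and set
\[
E(n)=\sum_{j=0}^{n-1}\omega\bigl(re^{-\kappa j/2}\bigr).
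\]
Then $E(n)\le\kappa n/2$ and $E(n)=o(n)$. Partition $M$ into $k$ intervals of length at most $r/100$, called \emph{cells}, and put $C=\log100$. Note that $r$ and $k$ do not depend on $n$. We abbreviate $E=E(n)$.

\smallskip
\emph{Step 1: marked times.} Consider a point $x\in M$ and a word $s_1,\dots,s_n$ in $S$. For $0\le t\le n$, put
\[
g_t=s_t\cdots s_1,\qquad x_t=g_tx,\qquad a_t=\log|Dg_t(x)|,\qquad b_t=a_t-\kappa t.
\]
We mark the time $0$. Once $t$ is marked, we mark the first $t'\in(t,n]$ with $b_{t'}\ge b_t+C$, if there is one. From one marked time to the next, $b$ increases by an amount between $C$ and $C+L$. From the last marked time to $n$, it increases by less than $C$. If $t$ is marked, then $b_i\le b_t$ for all $i\le t$.

We claim that if $t$ is marked and $0\le i\le t$, then
\begin{equation}\label{e-distortion}
\Bigl|\log|D(g_ig_t^{-1})(y)|-(a_i-a_t)\Bigr|\le E(t-i)\qquad\text{for all }y\in B(x_t,r).
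\end{equation}
This is clear for $i=t$. If it holds for some $i\ge1$, then on $B(x_t,r)$ we have
\begin{equation}\label{e-contraction}
|D(g_ig_t^{-1})|\le e^{a_i-a_t+\kappa(t-i)/2}=e^{b_i-b_t}e^{-\kappa(t-i)/2}\le e^{-\kappa(t-i)/2}.
\end{equation}
So $g_ig_t^{-1}y$ is within $re^{-\kappa(t-i)/2}$ of $x_i$. Composing with $s_i^{-1}\in S$ therefore adds at most $\omega(re^{-\kappa(t-i)/2})$ to the error, which proves \eqref{e-distortion} for $i-1$. In the same way, \eqref{e-contraction} holds for all $0\le i\le t$.

\smallskip
\emph{Step 2: returns give sinks.} Suppose that $\sigma<\tau$ are marked, and that $x_\sigma$ and $x_\tau$ lie in the same cell. The element $f=g_\sigma g_\tau^{-1}$ sends $x_\tau$ to $x_\sigma$. By \eqref{e-contraction}, we have $|Df|\le e^{b_\sigma-b_\tau}\le1/100$ on $B(x_\tau,r)$. So $f$ maps the closed ball of radius $r/2$ about $x_\tau$ into the closed ball of radius $r/50$, and has a hyperbolic fixed point $p$ there. The ball $B(p,r/2)$ lies in $B(x_\sigma,r)\cap B(x_\tau,r)$, and $f$ contracts it to $p$.

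Let $q=g_\sigma^{-1}p=g_\tau^{-1}p$. By \eqref{e-distortion} with $t=\sigma$ and $i=0$, the interval $g_\sigma^{-1}B(p,r/2)$ contains the ball of radius $\frac r2e^{-a_\sigma-E}$ about $q$. It is contracted to $q$ by the iterates of $g_\sigma^{-1}fg_\sigma$. Using also \eqref{e-distortion} with $t=\tau$ and $i=0$, we conclude that
\begin{equation}\label{e-sink}
q\text{ is a sink of radius }\tfrac r2e^{-a_\sigma-E},\qquad\text{and}\qquad d(x,q)\le e^{-a_\tau+E}.
\end{equation}

\smallskip
\emph{Step 3: boundedly many returns carry the expansion.} Start with $\sigma=0$, and let $\tau\ge\sigma$ be the last marked time such that $x_\tau$ is in the cell of $x_\sigma$. Repeat this with $\sigma$ equal to the marked time following $\tau$, and so on. No cell is used twice, so this yields at most $k$ pairs. Keep those with $\sigma<\tau$, and call them $(\sigma_1,\tau_1),\dots,(\sigma_l,\tau_l)$, where $0\le l\le k$. Put $\tau_0=0$ and $\sigma_{l+1}=n$.

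At most $k-1$ of the passages from one marked time to the next lie outside the intervals $[\sigma_i,\tau_i]$. Hence $\sum_{i=1}^{l+1}(b_{\sigma_i}-b_{\tau_{i-1}})\le k(C+L)$, and so
\begin{equation}\label{e-gaps}
\sum_{i=1}^{l+1}(a_{\sigma_i}-a_{\tau_{i-1}})\le\kappa n+k(C+L).
\end{equation}
If there is no hyperbolic fixed point, then $l=0$ by Step 2. In that case \eqref{e-gaps} reads $a_n\le\kappa n+k(C+L)$, which proves (2).

\smallskip
\emph{Step 4: counting.} Assume now that there is no resilient pair. The \emph{type} of $(x;s_1,\dots,s_n)$ consists of $l$ and of the integers $\alpha_i=\lfloor a_{\sigma_i}\rfloor$ for $1\le i\le l+1$, and $\beta_i=\lfloor a_{\tau_i}\rfloor$ for $0\le i\le l$. Since $|a_t|\le Ln$ and $l\le k$, the number of types is bounded by a polynomial in $n$. As $a$ increases along marked times, we have $0=\beta_0\le\alpha_1\le\beta_1\le\dots\le\alpha_l\le\beta_l$. By \eqref{e-gaps},
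\begin{equation}\label{e-type}
\sum_{i=1}^{l+1}(\alpha_i-\beta_{i-1})\le\kappa n+k(C+L+1).
\end{equation}

Fix a type, and let $Z$ be the Borel set of points $x$ that have this type for some word. Put $R_i=e^{-\beta_i+E}$ and $\Lambda=16e/r$. We claim that, for $0\le i\le l$, the set $Z$ is covered by at most
\[
N_i=\prod_{j=1}^i\Lambda e^{\alpha_j-\beta_{j-1}+2E}
\]
closed balls of radius $R_i$. For $i=0$ this holds because $R_0\ge1$. Let $i\ge1$, and let $B$ be one of the balls of radius $R_{i-1}$. By \eqref{e-sink}, each $x\in Z\cap B$ is within $R_i\le R_{i-1}$ of a sink of radius $\theta_i=\frac r2e^{-\alpha_i-1-E}$. These sinks lie in the ball of radius $2R_{i-1}$ concentric with $B$. By Lemma \ref{l-sinks}, their number is at most
\[
1+\frac{4R_{i-1}}{\theta_i}=1+\frac{8e}{r}\,e^{\alpha_i-\beta_{i-1}+2E}\le\Lambda e^{\alpha_i-\beta_{i-1}+2E}.
\]
The closed balls of radius $R_i$ centred at them cover $Z\cap B$, and the claim follows.

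Taking $i=l$ and using \eqref{e-type}, we get
\[
e^{\alpha_{l+1}}\Leb(Z)\le2e^{\alpha_{l+1}}N_lR_l\le2\Lambda^k\exp\bigl((2k+1)E+\kappa n+k(C+L+1)\bigr).
\]
The right-hand side is $e^{\kappa n+o(n)}$, and does not depend on the type. Choosing for each $x$ a word that realises $\Delta_n(x)$, we see that $\Delta_n$ is at most the sum over all types of $e^{\alpha_{l+1}+1}\mathbf 1_Z$. This proves (1).
\end{proof}

\begin{cor}\label{c-lebesgue}
If a $C^1$ action has no resilient pair, then Lebesgue measure is tame. If it has no hyperbolic fixed point, then for all $S$ and $\delta>0$ there is an $(S,\delta)$-invariant measure with a positive continuous density.
\end{cor}

\begin{proof}
Let $\psi=\sum_{n\ge0}e^{-\delta n}\Delta_n\ge1$. By Proposition \ref{p-integral}, this function is integrable in the first case and continuous in the second. For $s\in S$ we have $(\Delta_n\circ s)|Ds|\le\Delta_{n+1}$, hence $(\psi\circ s)|Ds|\le e^\delta\psi$. So $\psi\,dx$ is $(S,\delta)$-invariant.
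\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t-main}]
Under \ref{i-res}, we may assume that the action is $C^1$. Lebesgue measure is then quasi-invariant, and it is tame by Corollary \ref{c-lebesgue}. Corollary \ref{c-criterion} gives \ref{i-C1}.
\end{proof}

To obtain paths, we interpolate between logarithms of densities, as Navas does in \cite{Navas2014}.

\begin{proof}[Proof of Theorem \ref{t-path}]
If a deformation to rotations exists, then condition \ref{i-C1} of Theorem \ref{t-main} holds, so there is no resilient pair. The derivative at a fixed point is invariant under $C^1$ conjugacy. So if the $h_t$ are $C^1$ diffeomorphisms, there is no hyperbolic fixed point.

Conversely, suppose that there is no resilient pair. Choose finite symmetric sets $1\in S_1\subset S_2\subset\cdots$ with union $G$. Corollary \ref{c-lebesgue} and Proposition \ref{p-measure} give probability measures $\mu_j=\psi_j\,dx$, for $j\ge1$, with $\psi_j>0$ almost everywhere. They satisfy \eqref{e-conformal} with continuous functions $c^j_g$, and $|c^j_g|\le1/j$ for $g\in S_j$. Put also $\psi_0=1$ and $c^0_g=\log Dg$. For every $j\geq 0$ we have, almost everywhere,
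\begin{equation}\label{e-cocycle}
c_g^j=\log\psi_j\circ g-\log\psi_j+\log Dg.
\end{equation}

For $t=j+\theta$ with $0\le\theta\le1$, let $\mu_t$ be the probability measure with density proportional to $\psi_j^{1-\theta}\psi_{j+1}^\theta$. This function is dominated by $\psi_j+\psi_{j+1}$, so $t\mapsto\mu_t$ is well defined and continuous in total variation. By \eqref{e-cocycle}, the measure $\mu_t$ satisfies \eqref{e-conformal} with
\[
c^t_g=(1-\theta)c^j_g+\theta c^{j+1}_g.
\]
The homeomorphisms $h_t(x)=\mu_t([0,x])$ depend continuously on $t$, and $h_0=\mathrm{id}$. They and their inverses are absolutely continuous, since $\mu_t$ is equivalent to Lebesgue measure. By \eqref{e-derivative}, the path $h_t\rho(g)h_t^{-1}$ is continuous in $\Diff^1_+(M)$, and its derivative tends uniformly to $1$. On the interval, it therefore converges to the identity. On the circle, its rotation number is constant, and it converges to the rotation by this number. This proves (1).

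If there is no hyperbolic fixed point, take instead for $\mu_j$ a normalised $(S_j,1/j)$-invariant measure with positive continuous density, as given by Corollary \ref{c-lebesgue}. Then \eqref{e-cocycle} defines continuous functions with $|c^j_g|\le1/j$ for $g\in S_j$, and the same construction applies. Now every $\mu_t$ has a positive continuous density, so $h_t$ is a $C^1$ diffeomorphism. This proves (2).
\end{proof}

Corollary \ref{c-connected} follows, since every action of such a group is joined by a path to the trivial one. We finish with a family of actions showing that zero entropy lies strictly between subexponential growth of orbits and the absence of resilient pairs.

\begin{exmp}\label{e-wreath}
Let $b\in\Homeo_+([0,1])$ satisfy $b(x)>x$ on $(0,1)$, and let $J=(x_0,b(x_0))$ for some $x_0\in(0,1)$. Identify $J$ with $\R$, and each $b^iJ$ with $J$ by means of $b^i$. Given real numbers $(\ell_i)_{i\in\Z}$, let $a$ act on $b^iJ$ as the translation by $\ell_i$, and fix all other points. The conjugates $b^iab^{-i}$ commute, so we get an action of $\Z\wr\Z$. Let $S=\{1,a^{\pm1},b^{\pm1}\}$.

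This action has no resilient pair. Indeed, both elements of such a pair would have a fixed point in $(0,1)$. They would then lie in the abelian group generated by the conjugates of $a$. Note also that, for any $\epsilon_0,\dots,\epsilon_{n-1}\in\{0,1\}$, some element of $S^{3n}$ acts on $J$ as the translation by $\sum_i\epsilon_i\ell_i$.

Suppose first that the $\ell_i$ are bounded and linearly independent over $\mathbb Q$. The sums above are distinct, so all orbits except those of $0$, $1$ and $x_0$ grow exponentially. On the other hand, an element of $S^n$ maps $J$ to some $b^iJ$ with $|i|\le n$, by a translation of size $O(n)$. Hence $P_S(U,n)=O(n^2)$ for every open interval $U\subset J$, and likewise for $U\subset b^iJ$. Every open interval contains one of these, so the action has zero entropy. It is therefore conjugate to a $C^1$ action.

Suppose next that $\ell_i=2^i$, so that $b^{-1}ab=a^2$. The same sums give $P_S(U,3n)\ge2^n$ for $U=(0,1)\subset\R\cong J$. By Theorem \ref{t-main}, this action of the Baumslag--Solitar group is not conjugate to a $C^1$ action, as was known from \cite{CC,GL}.
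\end{exmp}

\end{document}
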